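\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremrandom}{Theorem \ref{thm:random}}
\newtheorem*{theoremall}{Theorem \ref{thm:all}}
\newtheorem*{corollaryfunctions}{Corollary \ref{cor:functions}}
\newtheorem*{corollarylaws}{Corollary \ref{cor:laws}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{F_r}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dprim}{d_{\mathrm{prim}}}
\newcommand{\dsimp}{d_{\mathrm{simp}}}
\newcommand{\fprim}{f_{\mathrm{prim}}}
\newcommand{\fsimp}{f_{\mathrm{simp}}}

\begin{document}

\title[The primitivity index]{On the index at which an element of a free group
becomes primitive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every nontrivial element of a free group belongs to a basis of some subgroup of
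finite index. The least such index is called the primitivity index of the
element. Gupta and Kapovich showed that for a random word of length $n$ it lies
between $c\log^{1/3}n$ and $n$, and asked for its actual behavior. We prove
that it is $n^{1/3}$, up to a factor of $O(\log^{1/3}n)$. The lower bound comes
from words whose Whitehead graphs have no cut vertex in any cover of small
degree.

We also prove that every word of length $n$ which is not a proper power has
primitivity index $O(n^{4/5}\log^3n)$, although the corresponding function for
curves on surfaces is linear. It follows that every nontrivial word of length
$n$ lies outside a subgroup of index $O(n^{4/5}\log^3n)$, and that laws of the
symmetric group $S_d$ have length at least $d^{5/4-o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\F$ be the free group with basis $a_1,\dots,a_r$, where $r\geq2$ is fixed.
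We are interested in how far one must descend among the subgroups of $\F$
before a given element becomes part of a basis. The question is modeled on one
about surfaces. Scott \cite{Scott} proved that a closed geodesic on a
hyperbolic surface lifts to a simple closed geodesic in a finite cover. Patel
\cite{Patel} bounded the degree of the cover linearly in the length of the
geodesic, and Gaster \cite{Gaster} showed that a linear bound is optimal. Even
a random curve of length $n$ on a punctured surface needs degree at least of
order $n/\log n$, by work of Aougab and Gaster \cite{AG}.

For free groups the role of Scott's theorem is played by a theorem of M.~Hall
\cite{Hall}. Its quantitative study was begun by Gupta and Kapovich \cite{GK},
to whom the following definition is due.

\begin{definition}[$\dprim$ and $\dsimp$]
An element of a free group is \emph{primitive} if it belongs to a basis, and
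\emph{simple} if it belongs to a proper free factor. For $1\neq w\in\F$, the
\emph{primitivity index} $\dprim(w)$ is the least index of a subgroup of $\F$
which contains $w$ as a primitive element. The \emph{simplicity index}
$\dsimp(w)$ is the least index of a subgroup which contains $w$ as a simple
element. We write $\fprim(n)$ and $\fsimp(n)$ for the maxima of these indices
over the nontrivial elements of length at most $n$ which are not proper powers.
\end{definition}

Both indices are conjugacy invariants, and $\dsimp(w)\leq\dprim(w)\leq|w|$.
Proper powers are excluded because $\dprim(a_1^n)=n$ for trivial reasons.

The known bounds are far apart. Gupta and Kapovich proved that
$\fsimp(n)\geq c\log n/\log\log n$, and that a random reduced word $w_n$ of
length $n$ has $\dsimp(w_n)\geq c\log^{1/3}n$. Kapovich and Simon \cite{KS}
found words in $F_2$ whose primitivity index is of order $\log n$. We know of
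no earlier upper bound better than linear, even for random words. Gupta and
Kapovich asked for the actual behavior of $\dprim(w_n)$ and $\dsimp(w_n)$, and
in particular whether they are sublinear. We determine the exponent:

\begin{theoremrandom}
There are constants $c,C>0$, depending only on $r$, such that with probability
tending to $1$ a uniformly random reduced word $w_n$ of length $n$ satisfies
\[c\,(n/\log n)^{1/3}\leq\dsimp(w_n)\leq\dprim(w_n)\leq C\,n^{1/3}.\]
\end{theoremrandom}

For the lower bound we borrow the idea behind the $i$-length of Sabalka and
Savchuk \cite{SS}, which they used to find quasiflats in the edge splitting
complex. A subword whose Whitehead graph has no cut vertex is an obstruction
which no surrounding letters can remove, and a theorem of Whitehead and
Stallings turns such subwords into lower bounds. Subwords of this kind were
used earlier by Bardakov, Shpilrain and Tolstykh \cite{BST}. They also appear
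in \cite{GK}, where a random word is required to contain a prescribed subword;
this is the source of the logarithm there. We instead test the cut vertex
condition separately at each vertex of a cover. The condition then holds so
often that a single word satisfies it in all covers of small degree at once, by
the counting argument which Aleliunas, Karp, Lipton, Lov\'asz and Rackoff
\cite{AKLLR} used for universal traversal sequences.

The upper bound shows that this obstruction is nearly optimal. It adapts the
linear algebra of double covers used by Borodin, Ruzzo and Tompa \cite{BRT} to
bound the length of traversal sequences from below.

Randomness is not needed for a sublinear bound. By cutting a word into pieces
and routing many pieces through one graph, we obtain:

\begin{theoremall}
If $w\in\F$ has length $n\geq2$ and is not a proper power, then
$\dprim(w)\leq Cn^{4/5}\log^3n$, where $C$ depends only on $r$.
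\end{theoremall}

Thus the index functions are neither logarithmic nor linear, and the analogy
with surfaces fails.

\begin{corollaryfunctions}
For all large $n$, both $\fsimp(n)$ and $\fprim(n)$ are at least
$c(n/\log n)^{1/3}$. Moreover $\fsimp(n)\leq2\lceil\sqrt n\,\rceil$ and
$\fprim(n)\leq Cn^{4/5}\log^3n$.
\end{corollaryfunctions}

We do not determine the exponents of these two worst case functions, and we do
not remove the factor $\log^{1/3}n$ in Theorem \ref{thm:random}.

Theorem \ref{thm:all} also bears on residual finiteness, a connection pointed
out by Bou-Rabee in the appendix to \cite{GK}. Buskin \cite{Buskin} proved that
a nontrivial word of length $n$ lies outside some subgroup of index at most
$n/2+2$. Equivalently, a \emph{law} of $S_d$, meaning a nontrivial word killed
by every homomorphism to $S_d$, has length at least $2d-O(1)$. Kozma and Thom
\cite{KT} constructed laws of quasipolynomial length. To our knowledge no
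superlinear lower bound has appeared.

\begin{corollarylaws}
Every element of $\F$ of length $n\geq2$ lies outside some subgroup of index at
most $Cn^{4/5}\log^3n$. Every law of $S_d$ in $\F$, $d\geq2$, has length at
least $c\,d^{5/4}/\log^4d$.
\end{corollarylaws}

Section \ref{sec:graphs} translates the two indices into the language of
graphs. Section \ref{sec:blocking} introduces blocking paths and ends with the
lower bound. In Section \ref{sec:random} we prove the upper bound for random
words. Section \ref{sec:all} treats arbitrary words and concludes with the
corollaries.

\section{Two interpretations of a subgroup of finite index}\label{sec:graphs}

All constants, including those implied by $O(\cdot)$, depend only on $r$. An
event holds \emph{with high probability} if its probability tends to $1$ as
$n\to\infty$.

The first interpretation is by graphs \cite{Stallings83}. Our graphs have
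oriented edges labeled by $a_1,\dots,a_r$, and an edge crossed backwards reads
the inverse letter. A graph is \emph{folded} if at each vertex each of the $2r$
letters can be read in at most one way. It is a \emph{cover} if each letter can
be read in exactly one way, and its \emph{degree} is then its number of
vertices. Subgroups of index $d$ are the fundamental groups of connected based
covers of degree $d$. A \emph{leaf} is a vertex of valence one.

The second interpretation is by permutations. A cover with vertex set $V$ is an
$r$-tuple of permutations of $V$, and a folded graph is an $r$-tuple of partial
bijections. A \emph{random cover} is given by $r$ independent uniform
permutations; it need not be connected.

\begin{lemma}\label{lem:graphs}
Let $\Delta$ be a connected folded graph with $d$ vertices, and let $\lambda$
be a loop in $\Delta$ labeled by a conjugate of $w\neq1$.
\begin{enumerate}
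\item If $\lambda$ is primitive in $\pi_1\Delta$, then $\dprim(w)\leq d$. This
is the case if $\lambda$ crosses some edge exactly once.
\item If $\Delta$ is a cover and $\lambda$ misses a vertex, then
$\dsimp(w)\leq d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extending the partial bijections embeds $\Delta$ in a cover of degree $d$, and
the fundamental group of a connected subgraph is a free factor. An edge crossed
exactly once by a loop is nonseparating. In the basis given by a spanning tree
omitting that edge, the loop contains one generator exactly once, so it is
primitive. This proves (1). For (2), a proper connected subgraph of a finite
connected graph without leaves has smaller rank.
\end{proof}

It will be convenient to work with cyclically reduced words. Write
$w_n=gw'g^{-1}$ without cancellation, with $w'$ cyclically reduced. The number
of possible $g$ depends only on $|w'|$, so $w'$ is uniform among the cyclically
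reduced words of its length. Also $|w'|\geq n/3$ with high probability, since
otherwise the first third of $w_n$ determines the last third. It therefore
suffices to prove Theorem \ref{thm:random} for a uniformly random cyclically
reduced word. At least two thirds of the reduced words of length $n$ are
cyclically reduced, so any property which holds with high probability for
reduced words also does so for cyclically reduced words.

\section{The Notion of a Blocking Path}\label{sec:blocking}

\subsection{Defining Blocking Paths}~\\
The word $a_1^2a_2^2$ is not simple in $F_2$, because its Whitehead graph is a
circle. It is a product of two basis elements in the subgroup of words of even
length. The reason is that in the corresponding cover its four turns are
divided between two vertices. To survive in a cover, the obstruction should be
present at every vertex.

\begin{definition}[Whitehead graphs]
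A \emph{direction} at a vertex $v$ of a graph $\Gamma$ is an end of an edge at
$v$, and a \emph{turn} is a pair of distinct directions at one vertex. Let
$\lambda$ be a reduced path or a cyclically reduced loop. Its \emph{Whitehead
graph} $W_v(\lambda)$ has the directions at $v$ as vertices, and one edge for
each passage of $\lambda$ through $v$, joining the two directions used. For a
loop we include the passage through the basepoint.
\end{definition}

\begin{definition}[blocking path]
A graph is \emph{$2$-connected} if it has at least three vertices and the
deletion of any one vertex leaves it connected. We call $\lambda$
\emph{blocking} if $W_v(\lambda)$ is $2$-connected for every vertex $v$ of
$\Gamma$.
\end{definition}

When $\Gamma$ has one vertex, this is the condition placed on each piece in the
definition of simple $i$-length in \cite{SS}. A path or loop with a blocking
subpath is blocking, and so is any path in a cover which crosses every turn.

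\begin{theorem}[\cite{Whitehead,Stallings99}]\label{thm:whitehead}
In a graph with one vertex and at least two edges, a cyclically reduced loop
representing a simple element has a Whitehead graph which is disconnected or
has a cut vertex.
\end{theorem}

\subsection{Properties of Blocking Paths}

\begin{lemma}\label{lem:blocking}
A blocking loop in a finite connected graph $\Gamma$ is not simple in
$\pi_1\Gamma$.
\end{lemma}

\begin{proof}
We show that the loop remains blocking when an edge with distinct endpoints
$v,v'$ is collapsed. The lemma then follows from Theorem \ref{thm:whitehead} by
collapsing a spanning tree.

Let $e,e'$ be the directions of the edge at $v,v'$. The loop remains cyclically
reduced. Its Whitehead graph at the new vertex consists of $W_v-e$ and
$W_{v'}-e'$, with one edge between them for each crossing of the collapsed
edge. In particular each neighbor of $e$ in $W_v$ is joined to $W_{v'}-e'$.
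Delete a vertex $x$, say from $W_v-e$. The graph $W_{v'}-e'$ is connected.
Since $W_v-x$ is connected, each component of $W_v-\{e,x\}$ contains a neighbor
of $e$. So what remains is connected.
\end{proof}

\begin{lemma}\label{lem:hitting}
Fix a connected cover of degree at most $d$, a vertex, and a turn. The path
from that vertex labeled by $w_n$ misses the turn with probability at most
$Ce^{-cn/d^2}$.
\end{lemma}

\begin{proof}
The path is a nonbacktracking random walk, which is a Markov chain on the
$q\leq2rd$ directed edges. The chain is irreducible, as it is on any finite
connected graph with all valences at least three. Each state has $2r-1$
successors and $2r-1$ predecessors. Hence the stationary measure is uniform,
and the expected return time to each state is $q$.

Let $H(y,x)$ be the expected time to reach $x$ from $y$. Conditioning a return
to $x$ on its first step shows that $H(y,x)\leq(2r-1)q$ when $y$ is a successor
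of $x$. For general $y$, apply the triangle inequality for $H$ along a shortest
chain of successors from $x$ to $y$. This gives $H(y,x)\leq(2r-1)q^2$. So, from
any state, the walk crosses the given turn within $2(2r-1)q^2+1$ steps with
probability at least $1/(4r-2)$. Now divide $w_n$ into disjoint subwords of
this length.
\end{proof}

\begin{theorem}\label{thm:lower}
With high probability, a uniformly random cyclically reduced word $w$ of length
$n$ satisfies $\dsimp(w)\geq c(n/\log n)^{1/3}$.
\end{theorem}

\begin{proof}
There are at most $d(d!)^r$ connected based covers of degree at most $d$, and
each has at most $4r^2d$ turns. By Lemma \ref{lem:hitting}, the probability
that $w$ labels a path which is not blocking in one of them is at most
$\exp(Cd\log d-cn/d^2)$. This tends to $0$ when $d$ is a small enough multiple
of $(n/\log n)^{1/3}$. Outside this event, Lemma \ref{lem:blocking} shows that
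$w$ is not simple in any subgroup of index at most $d$ containing it.
\end{proof}

\section{The Index of a Random Word}\label{sec:random}

\subsection{Returns to a Vertex}~\\
We begin with the simplest form of the argument, which is that of \cite{BRT}.

\begin{lemma}\label{lem:simple}
Every $w\neq1$ of length at most $n$ satisfies
$\dsimp(w)\leq2\lceil\sqrt n\,\rceil$.
\end{lemma}

\begin{proof}
Let $d=\lceil\sqrt n\,\rceil$. Since $r\geq2$, some epimorphism $\F\to\Z$ kills
$w$. So $w$ labels a loop in a connected cover $\Gamma$ of degree $d$. Some
vertex $v$ is visited $k\leq n/d\leq d$ times, and by Lemma \ref{lem:graphs} we
may assume $k\geq1$. The visits divide the loop into $k$ loops at $v$. The
group $\pi_1(\Gamma,v)$ has rank $(r-1)d+1>k$, so a subgroup of index two
contains all of them. In the corresponding double cover our loop has a closed
lift which misses one preimage of $v$. Apply Lemma \ref{lem:graphs} again.
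\end{proof}

A random word moves diffusively around a cyclic cover of degree $d$. Only about
$n/d^2$ of its returns to a vertex come from far away, and we will arrange that
only these impose linear conditions. This accounts for the exponent $1/3$.

\subsection{Properties of the Height Function}~\\
Write $a=a_1$ and $b=a_2$. For a reduced word $w$, let $w[s,t]$ be the subword
formed by letters $s+1,\dots,t$. The \emph{height} $h(t)$ is the exponent sum
of $a$ in $w[0,t]$. A \emph{free letter} is an occurrence of $b^{\pm1}$ which
is both preceded and followed by a letter from $\{a,a^{-1}\}$. It has a well
defined height. Put
\[\kappa=4/(2r-1)^2,\qquad \rho=\lceil(1024n/\kappa)^{1/3}\rceil.\]

\begin{lemma}\label{lem:height}
With high probability a random reduced word $w$ of length $n$ has the following
properties.
\begin{enumerate}
\item Any family of intervals $[t,t']$ with disjoint interiors and
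$|h(t')-h(t)|\geq\rho$ has at most $128n/\rho^2$ members.
\item There is a free letter, in some position $m$ and at some height
$-k\leq-2\rho$, such that $h$ first takes the value $-k$ at time $m-1$, and
after time $m$ it reaches $-k+2\rho$ before taking the value $-k$ again.
\item If a subword of $w$ or $w^{-1}$ has $a$-exponent sum $2\rho$, then it
contains free letters at no fewer than $\kappa\rho/2$ of the heights
$\rho,\dots,2\rho-1$, measured from its beginning.
\end{enumerate}
\end{lemma}

\begin{proof}
Continue $w$ to an infinite random reduced word. Put $X_t=h(t)-h(t-1)$ and
$X_0=0$. The conditional expectation of $X_{t+1}$ given the past is
$-X_t/(2r-1)$. Hence $Y_t=h(t)-X_t/(2r)$ is a martingale. Its increments have
absolute value at most $1$ and conditional variance bounded away from $0$.

(1) Let $\theta_0=0$, and let $\theta_{j+1}$ be the first $t>\theta_j$ with
$|h(t)-h(\theta_j)|\geq\rho/2$. For each interval as in (1), some $\theta_j$
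lies in $(t,t']$. By Doob's inequality, $\theta_{j+1}-\theta_j>\rho^2/32$ with
conditional probability at least $1/2$. Put $M=\lceil128n/\rho^2\rceil$. If
$\theta_M\leq n$, then at most a quarter of the first $M$ gaps are this long.
The probability of this is exponentially small in $M$, and $M\to\infty$.

(2) Let $\tau_k$ be the first time at which $h=-k$, and let
$K=\lfloor n^{2/5}\rfloor$. By optional stopping, $h$ leaves the interval
$(-K,n^{9/20})$ in expected time $O(Kn^{9/20})=o(n)$, and it leaves at the
bottom with probability $1-o(1)$. So $\tau_K\leq n$ with high probability.

Say that trial $k$ succeeds if the two letters after time $\tau_k$ are $ba$,
and $h$ then reaches $-k+2\rho$ before $-k$. By optional stopping again, its
conditional probability given the word up to time $\tau_k$ is
\[\frac1{(2r-1)^2}\cdot\frac{1-1/r}{2\rho-1/r}\geq\frac c\rho.\]
The trial is decided by time $\tau_{k+1}$. Since $K/\rho\to\infty$, with high
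probability some trial with $2\rho\leq k<K$ succeeds.

(3) Fix a starting time $s$. When $h$ first reaches $h(s)+j$ after time $s$,
where $j\geq1$, the next letter is free with conditional probability $\kappa$.
This is decided by the time $h$ first reaches $h(s)+j+1$. So the probability of
fewer than $\kappa\rho/2$ successes for $\rho\leq j<2\rho$ is at most
$e^{-c\rho}$. Sum over $s$, and note that $w^{-1}$ is distributed as $w$.
\end{proof}

\begin{theorem}\label{thm:random}
With high probability,
\[c\,(n/\log n)^{1/3}\leq\dsimp(w_n)\leq\dprim(w_n)\leq C\,n^{1/3}.\]
\end{theorem}

\begin{proof}
By Section \ref{sec:graphs} and Theorem \ref{thm:lower}, it remains to show
that a random cyclically reduced word $w$ of length $n$ has
$\dprim(w)\leq36\rho$ with high probability.

Inverting a free letter preserves cyclic reducedness, the heights, and the
positions of the free letters. Condition on $w$ up to such inversions, and
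assume the properties in Lemma \ref{lem:height}. The signs of the free letters
are then independent and uniform. Take the least $m$ as in (2), and put
$u=w[m,n]\,w[0,m-1]$. Thus $w$ is a cyclic permutation of $ub^{\pm1}$. The
heights of both $u$ and $u^{-1}$ climb to $2\rho$ before returning to $0$, and
these climbs are subwords of $w$ and $w^{-1}$.

Cut $u$ into \emph{trips} at the times when its height is $0$ modulo $4\rho$.
Let $J=\{\rho,\dots,2\rho-1\}\subset\Z/4\rho$. To a trip associate the vector
in $(\Z/3)^J$ whose $j$th entry is the exponent sum of the letters $b^{\pm1}$
which it reads at height $j$. Let $x$ be the vector of the first trip, and let
$V$ be the span of the others. A trip with nonzero vector moves at least $\rho$
from its initial height, and all but at most one of the trips are subwords of
$w$. By (1),
\[\dim V\leq128n/\rho^2+1\leq\kappa\rho/8+1.\]

By (3), the first trip has $q\geq\kappa\rho/2$ free letters at distinct heights
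in $J$. Fix the signs of all other free letters, which fixes $V$. The condition
$x\in V$ confines the remaining $q$ signs to an affine subspace of $(\Z/3)^q$
of dimension at most $\dim V$. Points of that subspace are determined by a
fixed set of at most $\dim V$ coordinates. So
$\Pr(x\in V)\leq2^{\dim V-q}\to0$.

With high probability there is therefore a function $\xi\colon\Z/4\rho\to\Z/3$,
supported on $J$, which pairs to $1$ with $x$ and to $0$ with $V$. Applying the
same argument to $u^{-1}$, and translating heights by the final height of $u$,
gives a second function $\eta$. Define a cover on $\Z/4\rho\times(\Z/3)^2$ by
\[(j,y,z)\cdot a=(j+1,y,z),\qquad (j,y,z)\cdot b=(j,y+\xi(j),z+\eta(j)),\]
with the other generators acting trivially.

Read $u$ from $(0,0,0)$. Whenever the first coordinate returns to $0$, the
second is $1$. So the initial vertex is never revisited. Symmetrically, the
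third coordinate shows that the terminal vertex is visited only once. The two
endpoints are thus distinct leaves of the subgraph traced by $u$, each meeting
an edge labeled $a$. Join them by a new edge reading the letter $b^{\pm1}$
which was removed from $w$. The result is folded and has at most $36\rho$
vertices, and $ub^{\pm1}$ labels a loop crossing the new edge once. Lemma
\ref{lem:graphs} completes the proof.
\end{proof}

\section{The Index of an Arbitrary Word}\label{sec:all}

Suppose that several subwords of $w$ label paths between the same two vertices
of a cover, and do not meet those vertices in between. Open the cover at the
two vertices and let the paths continue into attached trees. If the letters of
$w$ surrounding the subwords are different, the paths separate there and end at
distinct leaves. They can then be joined to the rest of $w$ without any
folding, while sharing a single copy of the cover. This section carries out
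that plan. The surroundings are distinguished by their lack of a short period,
a device which Robson \cite{Robson} used to separate words by automata.

\subsection{Paths in a Random Cover}

\begin{lemma}\label{lem:return}
Let $u$ be a reduced word of length $k$, with $1\leq k\leq D/2$. Let
$v_0,\dots,v_k$ be the path labeled $u$ from a given vertex of a random cover
of degree $D$. The probability that $v_0$ or $v_k$ occurs more than once in
this sequence is at most $k(2\lceil\log_2k\rceil+1)/D$.
\end{lemma}

\begin{proof}
By symmetry we may take $v_0$ uniform and independent of the cover, and then
the same is true of each $v_i$. Call a path \emph{bad} if one of its endpoints
occurs in it more than once. For $k=1$ the probability is $1/D$.

Let $k\geq2$ and $m=\lceil k/2\rceil$. By induction, the probability that one
of $v_0,\dots,v_m$ and $v_m,\dots,v_k$ is bad is at most
$k(2\lceil\log_2k\rceil-1)/D$. If neither is bad, then $v_m$ occurs only once
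in the whole path. If the whole path is nevertheless bad, then $v_i=v_j$ for
some $i<m<j$ with $i=0$ or $j=k$. There are at most $k$ such pairs. It is
enough to show, for each of them, that
\begin{equation}\label{eqn:switch}
\Pr(v_i=v_j\text{ and }v_m\text{ occurs only once})\leq2/D.
\end{equation}

Starting at $v_i$, expose the edges of the path labeled $u[i,m-1]$, which ends
at $v_{m-1}$. Starting again at $v_i$, expose the path labeled $u[m,j]^{-1}$,
and call its endpoint $v'$. On the event in \eqref{eqn:switch} we have
$v'=v_m$, and the exposed edges are those of the steps from $i$ to $j$ other
than step $m$. Since $u$ is reduced and $v_m$ occurs only once, the edge of
step $m$ is not among them. Given the exposed edges, an unexposed edge leaving
$v_{m-1}$ with a specified label ends at $v'$ with probability at most
$1/(D-k)$. This proves \eqref{eqn:switch}.
\end{proof}

\subsection{Defining Pieces}~\\
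Until the proof of Theorem \ref{thm:all}, let $w$ be a cyclically reduced word
of large length $n$ which is not a proper power. Put
\[P=\lceil n^{2/5}\rceil,\qquad \ell=\lceil n^{3/5}\rceil.\]
Let $\gamma$ be the axis of $w$ in the Cayley tree of $\F$, with consecutive
vertices $\gamma(t)$, $t\in\Z$. We write $w[s,t]$ for the label of
$\gamma[s,t]$.

A line in the tree is \emph{periodic} if its label has a period at most $P$. By
the theorem of Fine and Wilf \cite{FW}, a word of length at least $p+p'-1$ with
periods $p$ and $p'$ has period $\gcd(p,p')$. Consequently, two periodic lines
which share $2P-1$ edges are equal.

\begin{definition}[markers and joints]
An integer $t$ is a \emph{marker} if $\gamma[t,t+2P]$ lies on no periodic line;
equivalently, if $w[t,t+2P]$ has no period at most $P$. A \emph{joint} is a
pair of markers $(t,t')$ with $t'-t\geq20P$ such that either $t'-t\leq40P$ or
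there is no marker strictly between them. The joint is \emph{short} if
$t'-t\leq40P$, and \emph{long} otherwise.
\end{definition}

The set of markers is invariant under translation by $n$. It is nonempty, since
otherwise $\gamma$ would be periodic and $w$ a proper power. For a long joint
$(t,t')$, the segments $\gamma[s,s+2P]$ with $t<s<t'$ lie on a single periodic
line $Z$. As $t$ and $t'$ are markers,
\begin{equation}\label{eqn:run}
Z\cap\gamma=\gamma[t+1,\,t'+2P-1].
\end{equation}

\begin{lemma}\label{lem:joints}
There are joints $(t_i,t_i')$, $0\leq i\leq N$, with $1\leq N\leq n/\ell+1$,
such that $(t_N,t_N')=(t_0+n,t_0'+n)$ and $0\leq t_i-t_{i-1}'\leq2\ell$ for
$i\geq1$.
\end{lemma}

\begin{proof}
Each marker $m$ determines a joint $(t,t')$ with $m\leq t<m+20P$, as follows.
Let $t'$ be the first marker with $t'\geq m+20P$. Take $t=m$ if
$t'\leq m+40P$, and otherwise let $t$ be the marker preceding $t'$.

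Start with any joint $(t_0,t_0')$; it satisfies $t_0'\leq t_0+n$. Suppose that
$t_i'\leq t_0+n$ has been chosen. If $t_0+n\leq t_i'+2\ell$, put $N=i+1$ and
stop. Otherwise take the joint determined by the last marker
$m\leq t_i'+\ell$. Then $t_i'\leq t_{i+1}\leq t_i'+2\ell$ and
$t_i'+\ell<t_{i+1}'\leq t_0+n$, the last inequality holding because $t_0+n$ is
a marker.
\end{proof}

\begin{definition}[pieces]
Let $1\leq i\leq N$, $\sigma=t_{i-1}'$ and $\tau=t_i$. The \emph{piece} $T_i$
is the subtree consisting of the \emph{main segment}
$\gamma[\sigma-4P,\tau+6P]$ and up to two further branches.
\begin{enumerate}
\item If $(t_i,t_i')$ is long, add the segment of its periodic line of length
$6P-1$ which leaves $\gamma$ at $\gamma(\tau+1)$.
\item If $(t_{i-1},t_{i-1}')$ is long, add the segment of its periodic line of
length $6P-1$ which leaves $\gamma$ at $\gamma(\sigma+2P-1)$.
\end{enumerate}
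The \emph{right tips} are $\gamma(\tau+6P)$ and the far end of branch (1). The
\emph{left tips} are $\gamma(\sigma-4P)$ and the far end of branch (2).
\end{definition}

By \eqref{eqn:run} the two branches lie on different periodic lines, so they
share fewer than $2P$ edges. The tips are therefore distinct leaves of $T_i$.
Reversing $\gamma$ interchanges left and right, with $\sigma+2P$ playing the
role of $\tau$.

\begin{definition}[realization]
A \emph{realization} of a set of pieces is a label preserving map from their
disjoint union onto a folded graph, which sends the tips to pairwise distinct
leaves. Its \emph{size} is the number of vertices of that graph.
\end{definition}

\subsection{Properties of Realizations}~\\
The first lemma reassembles $w$ from its pieces. The next two produce a small
realization.

\begin{lemma}\label{lem:glue}
If $T_1,\dots,T_N$ have a realization of size $M$, then
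\[\dprim(w)\leq M+O(NP\log^2n).\]
\end{lemma}

\begin{proof}
For each joint $(t,t')=(t_i,t_i')$, $1\leq i\leq N$, we connect the right tips
of $T_i$ to the left tips of $T_{i+1}$ by new arcs. Here $T_{N+1}$ is the
translate of $T_1$ by $n$ along $\gamma$, and is identified with $T_1$.

If the joint is short, add one arc $A$ labeled $w[t+6P,t'-4P]$.

Suppose the joint is long, with line $Z$ of period $p\leq P$. Let $R$ be the
length of the segment \eqref{eqn:run}, so $40P\leq R\leq n+2P$. The multiples
of $p$ within $12P$ of $R$ have the form $jp$, for at most $25P/p$ positive
integers $j\leq2n$. Together these integers have $O((P/p)\log n)$ prime
divisors. Since the $k$th prime is $O(k\log k)$, some prime
$q=O((P/p)\log^2n)$ divides none of them. Thus $R$ is at distance more than
$12P$ from every multiple of $qp$.

The pieces $T_i$ and $T_{i+1}$ contain the segments of $Z$ of radius $6P-1$
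about the two ends of \eqref{eqn:run}, and the endpoints of these segments are
the four tips in question. By the choice of $q$, the two segments embed
disjointly in the labeled circle of length $qp$ covered by $Z$. Attach copies
of the two complementary arcs of the circle to the corresponding tips. One of
them, $A$, joins the tips of the main segments; call the other $B$. The circle
now maps to a loop $\omega$, based at the initial vertex of $A$, which crosses
each of $A$ and $B$ once. The word $w[t+6P,t'-4P]$ labels the path
$\omega^kA$ for some $k\geq0$.

In the resulting graph $\Delta$, each tip has valence two and lies in the
interior of a path with reduced label. So $\Delta$ is folded. It is connected
and has $M+O(NP\log^2n)$ vertices. The main segments and the paths across the
joints form a loop $\lambda$ labeled by a cyclic permutation of $w$.

If some joint is short, then $\lambda$ crosses its arc once, and we are done by
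Lemma \ref{lem:graphs}. Otherwise fix a long joint and write
$\lambda=\omega^k\lambda'$, where $\lambda'$ crosses $A$ once and misses $B$.
The loop $\omega$ shows that $B$ does not separate $\Delta$, and $\lambda'$
shows that $A$ does not separate $\Delta-B$. Choose a spanning tree omitting
one edge of $A$ and one edge of $B$. In the resulting basis we may first
replace the generator of $A$ by $\lambda'$, and then replace the generator of
$B$ by $\omega$. Hence $\omega^k\lambda'$ is primitive, and Lemma
\ref{lem:graphs} applies.
\end{proof}

Call a piece \emph{large} if $\tau-\sigma>10P$. A piece which is not large
realizes itself, with size $O(P)$. A large piece has $P$ \emph{entry times}
$s$, with $\sigma+2P\leq s<\sigma+3P$, and $P$ \emph{exit times} $t$, with
$\tau-P<t\leq\tau$. Let $\Lambda^+(t)$ be the set of labels of the first $6P$
edges of the paths from $\gamma(t)$ to the right tips. Define $\Lambda^-(s)$ in
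the same way, using $\gamma(s)$ and the left tips. Each of these sets has one
word for each relevant tip.

\begin{lemma}\label{lem:windows}
For a given large piece, a word belongs to $\Lambda^+(t)$ for at most two exit
times $t$, and to $\Lambda^-(s)$ for at most two entry times $s$.
\end{lemma}

\begin{proof}
By symmetry we consider only exit times $t<t^*$. It suffices to show that they
give different words in the direction of each right tip. If
$w[t,t+6P]=w[t^*,t^*+6P]$, then $w[t,t^*+6P]$ has period $t^*-t<P$. This word
contains $w[\tau,\tau+2P]$, which is impossible as $\tau$ is a marker.

Suppose the words toward the end of branch (1) agree. Then the element of $\F$
taking $\gamma(t)$ to $\gamma(t^*)$ takes one of these paths of length $6P$ to
the other. The last $2P$ edges of both lie on the periodic line $Z$ of the
joint, so this element preserves $Z$. But $\gamma(t)$ and $\gamma(t^*)$ are at
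different distances from $Z$.
\end{proof}

Fix an integer $D=O(\ell\log n)$ large enough that the bound in Lemma
\ref{lem:return} is at most $1/2$ for all $k\leq2\ell$.

\begin{lemma}\label{lem:pack}
Every set of $K\leq P/16$ large pieces has a subset of $K'\geq KP/(4D)$ pieces
with a realization of size $D+O(K'P)$.
\end{lemma}

\begin{proof}
Take a random cover $\Gamma$ of degree $D$ with a fixed vertex $o$.
Independently, choose a uniform vertex $y$, and a uniform entry time $s_i$ for
each piece $T_i$ in the set. Say that $T_i$ is \emph{caught} with exit time
$t$ if $y\neq o$ and the path from $o$ labeled $w[s_i,t]$ ends at $y$, meeting
$\{o,y\}$ only at its ends. There is at most one such $t$, and we call it
$e_i$. By Lemma \ref{lem:return}, each exit time occurs with probability at
least $1/(2D)$. So $T_i$ is caught with probability at least $P/(2D)$.

Say that two caught pieces $T_i,T_j$ \emph{conflict} if $\Lambda_i^-(s_i)$
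meets $\Lambda_j^-(s_j)$, or $\Lambda_i^+(e_i)$ meets $\Lambda_j^+(e_j)$.
Condition on $\Gamma$, $y$ and $s_i$, with $T_i$ caught, and let $j\neq i$.
Different values of $s_j$ for which $T_j$ is caught give different values of
$e_j$. Indeed, if two gave the same value, then reading backwards from $y$
would show that the longer path meets $o$ in its interior. By Lemma
\ref{lem:windows}, at most $4+4$ values of $s_j$ therefore produce a conflict
with $T_i$. So $T_i$ conflicts with some piece with conditional probability at
most $8K/P\leq1/2$. Taking expectations, we find an outcome in which
$K'\geq KP/(4D)$ pieces are caught and no two of them conflict.

Delete $o$ and $y$ from $\Gamma$, and give each of the $4r$ edge ends which
were attached to them a new endpoint of its own. At each new endpoint attach a
rooted infinite tree, so as to obtain a cover $\hat\Gamma$. For each of our
$K'$ pieces, the path labeled $w[s_i,e_i]$ survives in $\hat\Gamma$ and extends
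uniquely to a label preserving map $T_i\to\hat\Gamma$. The part of $T_i$ beyond
$\gamma(e_i)$ embeds in a tree rooted at a copy of $y$. The part before
$\gamma(s_i)$ embeds in a tree rooted at a copy of $o$.

Within these trees, the image of the pieces is the union of the paths from the
roots to the images of the tips. These paths have lengths between $6P$ and
$7P$. As there are no conflicts, any two with a common root separate within
their first $6P$ edges. So the tips map to distinct leaves of the image, which
has $D+O(K'P)$ vertices.
\end{proof}

\subsection{The Primitivity Index is Not Linear}

\begin{theorem}\label{thm:all}
If $w\in\F$ has length $n\geq2$ and is not a proper power, then
$\dprim(w)\leq Cn^{4/5}\log^3n$.
\end{theorem}

\begin{proof}
We may assume that $w$ is cyclically reduced and that $n$ is large. By Lemma
\ref{lem:joints} there are $N=O(P)$ pieces. Divide the large ones into $O(1)$
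sets of at most $P/16$ pieces. In each set, apply Lemma \ref{lem:pack}
repeatedly to the pieces not yet realized. Each application removes a
proportion at least $P/(4D)$, so $O((D/P)\log n)$ applications exhaust the set.
Take the disjoint union of these realizations and of the pieces which are not
large. This realizes all the pieces, with size
\[O\Bigl(\frac{D^2}P\log n+NP\Bigr)=O(n^{4/5}\log^3n).\]
Since $NP\log^2n=O(n^{4/5}\log^2n)$, Lemma \ref{lem:glue} gives the theorem.
\end{proof}

\begin{corollary}\label{cor:functions}
For all large $n$, both $\fsimp(n)$ and $\fprim(n)$ are at least
$c(n/\log n)^{1/3}$. Moreover $\fsimp(n)\leq2\lceil\sqrt n\,\rceil$ and
$\fprim(n)\leq Cn^{4/5}\log^3n$.
\end{corollary}

\begin{proof}
Only $O(n(2r-1)^{n/2})$ cyclically reduced words of length $n$ are proper
powers, so the lower bound follows from Theorem \ref{thm:lower}. The upper
bounds are Lemma \ref{lem:simple} and Theorem \ref{thm:all}.
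\end{proof}

\begin{corollary}\label{cor:laws}
Every element of $\F$ of length $n\geq2$ lies outside some subgroup of index at
most $Cn^{4/5}\log^3n$. Every law of $S_d$ in $\F$, $d\geq2$, has length at
least $c\,d^{5/4}/\log^4d$.
\end{corollary}

\begin{proof}
After conjugating, write $w=z^m$, where $m\geq1$, the word $z$ is not a proper
power, and $|z|\leq n/m$. By Theorem \ref{thm:all}, $z$ is primitive in a
subgroup $H$ of index $O((n/m)^{4/5}\log^3n)$. Choose a prime
$q=O(\log(2m))$ which does not divide $m$, and a homomorphism $H\to\Z/q$
sending $z$ to $1$. Its kernel does not contain $w$, and has index
$O(n^{4/5}\log^3n)$ in $\F$.

A law of $S_d$ acts trivially on the cosets of every subgroup of index at most
$d$, so it belongs to every such subgroup. Its length $n$ therefore satisfies
$d<Cn^{4/5}\log^3n$, which gives the second assertion.
\end{proof}

\end{document}
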